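\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\S{{\mathbb S}}
\def\D{{\mathbb D}}
\def\F{{\mathbb F}}
\def\M{{\mathcal M}}
\newcommand{\ep}{\varepsilon}

\title[On the growth of closed magnetic geodesics]{On the growth of closed magnetic geodesics for subcritical energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the closed orbits of exact magnetic flows on closed manifolds of any dimension. For almost every energy below Ma\~n\'e's critical value of the universal covering, a single closed magnetic geodesic forces at least $T^{2-o(1)}$ closed magnetic geodesics of the same energy and period at most $T$, provided that it is non-degenerate or locally minimizing and that its homotopy class has positive stable length.
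\end{abstract}

\maketitle

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\section*{Introduction}

This paper is about how fast the closed orbits of an exact magnetic flow multiply on a fixed energy level.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$ and let $\theta$ be a smooth $1$-form on $M$. The \emph{magnetic geodesics} solve the Euler--Lagrange equation of
\[
L(x,v)=\tfrac12|v|_x^2+\theta_x(v),
\]
and their energy $E=|v|^2/2$ is constant. Write $\T=\R/\Z$ and identify a $T$-periodic curve $\gamma$ with the pair $(x,T)$, where $x(s)=\gamma(sT)$. The closed magnetic geodesics of energy $\kappa>0$ are then the critical points of the smooth functional
\[
\S_\kappa(\gamma)=\int_0^T\bigl(L(\gamma,\dot\gamma)+\kappa\bigr)\,dt
\qquad\text{on}\qquad \M=H^1(\T,M)\times(0,+\infty).
\]
Ma\~n\'e's critical values $c_u\leq c_0$ are the infima of those $\kappa$ for which $\S_\kappa$ is non-negative on contractible curves and on null-homologous curves, respectively. We work in the subcritical range $0<\kappa<c_u$. There $\S_\kappa$ is unbounded from below on every component of $\M$, and the Palais--Smale condition can fail.

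Contreras \cite{con06} proved that almost every subcritical level carries a closed orbit. On surfaces, every subcritical level carries a local minimizer of $\S_\kappa$, by work of Taimanov \cite{tai92} and of Contreras, Macarini and Paternain \cite{cmp04}. Starting from this minimizer, Abbondandolo, Macarini and Paternain \cite{amp15} found three closed orbits on almost every subcritical level of an oriented surface, and infinitely many if the level is also non-degenerate. Together with Mazzucchelli they later removed the non-degeneracy assumption \cite{ammp17}. These results give no growth rate. Their proofs are two-dimensional, because they need the iterates of a local minimizer to be local minimizers. For recent results in higher dimension, see \cite{abm26} on existence at low energies and \cite{dms25} on growth for a special class of systems.

Let $N_\kappa(T)\in[0,+\infty]$ be the number of geometrically distinct closed magnetic geodesics of energy $\kappa$ and period at most $T$. The classical iteration arguments produce one new orbit for each prime, and so a growth of order $T/\log T$; see \cite{hin93} for closed geodesics on $S^2$ and \cite{gur13} for Hamiltonian diffeomorphisms with a non-contractible orbit. Albach \cite{alb25} proved that the growth exponent is at least $2$ for reversible Finsler metrics on $S^2$. Albach, Hryniewicz and Oancea \cite{aho26} ask whether this exponent, which is the one seen in integrable examples, is a general lower bound. They raise the question in particular for Hamiltonian systems with a non-contractible orbit. We prove such a bound for subcritical magnetic flows.

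The \emph{stable length} of a free homotopy class $a$ is $\|a\|=\lim_k\ell(a^k)/k$, where $\ell$ is the least length of a loop in the class. It satisfies $\|a^k\|=k\|a\|$. It is positive if $a$ is non-zero in $H_1(M;\R)$. It is positive for every non-trivial $a$ if $M$ admits a metric of non-positive curvature, for instance on tori and on oriented surfaces of positive genus. As in \cite{amp15}, a closed orbit is \emph{transversally non-degenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map.

\medskip

\noindent{\bf Theorem.} {\it Almost every $\kappa\in(0,c_u)$ has the following property. Suppose that some closed magnetic geodesic of energy $\kappa$ lies in a class of positive stable length and is either transversally non-degenerate or a local minimizer of $\S_\kappa$. Then
\begin{equation}\label{growth}
\liminf_{T\to\infty}\frac{\log N_\kappa(T)}{\log T}\geq 2
\qquad\text{and}\qquad
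\limsup_{T\to\infty}N_\kappa(T)\,\frac{\log T}{T^2}>0 .
\end{equation}}

\medskip

Nothing is assumed about the iterates of the given orbit, about the sign of its action, or about the other closed orbits. What the proof really uses is a homological condition on the class, introduced in Section \ref{sec:visible}. Under that condition, any two of the orbits we find differ in homotopy class or in action, so the count is not inflated by continuous families. On surfaces we obtain the following consequence.

\medskip

\noindent{\bf Corollary.} {\it If $M$ is an oriented surface and $c_u<c_0$, then \eqref{growth} holds for almost every $\kappa$ in some interval $(c_u-\ep,c_u)$.}

\medskip

The Theorem falls short of a complete answer in two ways. It says nothing about levels on which all closed orbits are contractible, and hence nothing about $S^2$. It also leaves open whether \emph{every} subcritical level has infinitely many closed orbits.

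Here is the idea of the proof. The given orbit produces homology in its class $a$ which persists over an interval of action values. For a prime $p$, the $p$-fold iterates are the fixed points of $\Z/p$ in the class $a^p$, and this homology persists equivariantly over an interval which is $p$ times longer. On the other hand, below $c_u$ any family of loops can be pushed down arbitrarily far at a fixed cost $C$. These two facts force about $p/C$ critical values in the class $a^p$. Summing over the primes gives quadratic growth.

Playing Smith theory against a uniform bound on the lifetime of homology classes is an idea of Shelukhin \cite{she22}, which Cineli, Ginzburg and G\"urel \cite{cgg24} used for Reeb flows. The push at fixed cost goes back to Bangert \cite{ban80} and to Taimanov's throwing out of cycles \cite{tai83}. In our setting Smith's inequality is not available, since there is no compactness. We replace it by a sequence of minimax values, defined by a relative cohomological index in the spirit of \cite{fh88}. Only $O(p)$ of them are needed, up to logarithmic factors, and they are monotone in $\kappa$. This allows a quantitative use of Struwe's argument \cite{str90}, which controls the periods. Finally, Yomdin's quantitative Sard theorem \cite{yom83} shows that few of the resulting orbits are $p$-fold iterates.

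\section{Visible homotopy classes}\label{sec:visible}

We give $\M$ the product of the standard $H^1$-metric and the Euclidean metric. The circle acts continuously by $\sigma\cdot(x,T)=(x(\cdot+\sigma),T)$, and its finite subgroups act by smooth isometries. We write $\M_a$ for the component of the class $a$ and $\gamma^p$ for the $p$-th iterate of $\gamma$. We use three standard facts.

\begin{enumerate}
\item[(A)] If $a$ is non-trivial, $T$ is bounded away from zero on every sublevel of $\S_\kappa$ in $\M_a$, and closed sublevels are complete. This follows from $\S_\kappa\geq \ell^2/2T-\|\theta\|_\infty\ell$, where $\ell$ is the length of the curve.
\item[(B)] A Palais--Smale sequence along which $T$ is bounded and bounded away from zero has a convergent subsequence \cite[Proposition 3.12]{con06}, \cite[Lemma 5.3]{abb13}.
\item[(C)] There are $\ep_0,\rho_0>0$ such that two points at distance less than $\rho_0$ are joined, in any given time $t\leq\ep_0$, by a unique minimizer of the Lagrangian action. It depends continuously on the end-points and on $t$ \cite[Section 4.1]{maz11}.
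\end{enumerate}

Set $X^s=\{\gamma\in\M_a\mid \S_\kappa(\gamma)<s\}$. We call $a$ \emph{visible at energy $\kappa$} if there are $s_0<s_1$ and classes
\[
e\in H^j(X^{s_1},X^{s_0};\Z),\qquad z\in H_j(X^{s_1},X^{s_0};\Z)
\]
with $\langle e,z\rangle\neq0$. A local minimizer $\alpha$ is \emph{strict} if $\S_\kappa>\S_\kappa(\alpha)$ near the circle $\T\cdot\alpha$, except on the circle itself.

\begin{Lemma}\label{visible}
Let $\alpha$ be a non-contractible critical point of $\S_\kappa$. If $\alpha$ is a strict local minimizer, or if it is prime and transversally non-degenerate, then its class is visible at energy $\kappa$.
\end{Lemma}

\begin{proof}
Let $c=\S_\kappa(\alpha)$. In the first case let $\mathcal U$ be the $r$-neighborhood of $\T\cdot\alpha$, with $r$ small. Then $\inf_{\partial\mathcal U}\S_\kappa>c$. Otherwise Ekeland's principle in the closed $2r$-neighborhood, together with (B), would give a point of $\partial\mathcal U$ with action $c$. Choose $s_0<c<s_1<\inf_{\partial\mathcal U}\S_\kappa$. Take for $e$ the characteristic function of $\mathcal U$ and for $z$ the point $\alpha$.

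In the second case $\T\cdot\alpha$ is a non-degenerate critical circle \cite[Section 1]{amp15}. Its negative bundle is trivial, because $\T$ acts freely on the circle. By the Morse--Bott lemma, the circle has a closed tubular neighborhood $\{|\xi_-|\leq r,\ |\xi_+|\leq r\}$ on which
\[
\S_\kappa=c-|\xi_-|^2+|\xi_+|^2 .
\]
Let $s_0=c-r^2/2$ and $s_1=c+r^2/2$. The set $\{\xi_-=0,\ |\xi_+|^2<r^2/2\}$ is a co-oriented submanifold of finite codimension, closed in $X^{s_1}$ and disjoint from $X^{s_0}$. Take for $e$ its Thom class and for $z$ the disc $\{\xi_+=0\}$ in one fiber.
\end{proof}

The next lemma will be used to discard iterates of short orbits.

\begin{Lemma}\label{sard}
For each $\kappa>0$ there is $C_1>0$ such that for all $\tau\geq1$ and $\ep\in(0,1]$, the critical values of $\S_\kappa$ on $\{T\leq\tau\}$ can be covered by $e^{C_1\tau}\ep^{-1/2}$ intervals of length $\ep$.
\end{Lemma}

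\begin{proof}
For $v\in E^{-1}(\kappa)$ let $\gamma_v$ be the magnetic geodesic with initial velocity $v$. Choose a smooth function $\Psi$ on $E^{-1}(\kappa)\times M$ such that
\[
\Psi(v,y)=-d_vL(v)\bigl[\exp_{\gamma_v(0)}^{-1}y\bigr]\qquad\text{for $y$ near $\gamma_v(0)$},
\]
and set
\[
F(v,T)=\int_0^T\bigl(L(\gamma_v,\dot\gamma_v)+\kappa\bigr)\,dt+\Psi(v,\gamma_v(T)).
\]
By the first variation formula, the differential of the integral is $P_T\,dq_T-P_0\,dq_0$, where $q_0,q_T$ are the end-points and $P_0,P_T$ the momenta there. If $\gamma_v$ is $T$-periodic, then $P_T=P_0$, the second term of $F$ vanishes, and its differential is $-P_0(dq_T-dq_0)$. So every critical value of $\S_\kappa$ on $\{T\leq\tau\}$ is a critical value of $F$ on the $2n$-dimensional manifold $E^{-1}(\kappa)\times[0,\tau]$. This manifold is covered by $O(\tau)$ standard charts. In them, by Gronwall's inequality, the derivatives of $F$ up to order $4n$ are bounded by $e^{O(\tau)}$.

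Yomdin's theorem \cite{yom83} states that if a function on the unit ball of $\R^d$ has $C^r$-norm at most $R$, then its critical values can be covered by $c(d,r)\bigl(1+(R/\ep)^{d/r}\bigr)$ intervals of length $\ep$. Apply it with $d=2n$ and $r=4n$.
\end{proof}

\section{Lowering the action at a fixed cost}

Let $\D\subset\mathbb C$ be the closed unit disc, on which $\sigma\in\T$ acts as multiplication by $e^{-2\pi i\sigma}$. This section is the only place where subcriticality is used.

\begin{Lemma}\label{push}
Let $0<\kappa_+<c_u$. There is $C>0$ such that for every $R>0$ there is a continuous $\T$-equivariant map $\Gamma:\M\times\D\to\M$ with the following properties, for all $\kappa\leq\kappa_+$:
\begin{enumerate}
\item $\Gamma(\gamma,0)=\gamma$;
\item $\S_\kappa(\Gamma(\gamma,\zeta))\leq\S_\kappa(\gamma)+C$ for every $\zeta\in\D$;
\item $\S_\kappa(\Gamma(\gamma,\zeta))\leq\S_\kappa(\gamma)-R$ for $|\zeta|=1$.
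\end{enumerate}
\end{Lemma}

\begin{proof}
We juxtapose curves without reparametrizing them, so that durations and actions add. We allow the trivial loop, whose duration is zero.

Choose a smooth contractible loop $\nu:[0,T_0]\to M$, based at some $q_0$, with $\S_{\kappa_+}(\nu)<0$. Let $y_t:[0,1]\to M$ be a smooth homotopy of loops based at $q_0$, from the constant loop to $\nu(T_0\,\cdot)$. Let $\nu_t$ be $y_t$ traversed in time $tT_0$. Since $|\dot y_t|=O(t)$, the loops $\nu_t$ have uniformly bounded speed. They join the trivial loop to $\nu$.

Cover $M$ by open balls $U_1,\dots,U_l$. For $q\in\overline{U_i}$ choose a path $\mu_{i,q}:[0,1]\to M$ from $q$ to $q_0$ which depends smoothly on $q$. We define loops $\omega^i_{q,r}$ based at $q$, for $r\geq0$. If $r\leq1$, the loop follows $\mu_{i,q}|_{[0,r]}$ and returns along the same path. If $r=1+k+t$, with $k\geq0$ an integer and $t\in[0,1]$, it is
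\[
\mu_{i,q}*\nu^k*\nu_t*\mu_{i,q}^{-1}.
\]
The $\S_{\kappa_+}$-action of $\omega^i_{q,r}$ is bounded above by some $C_0>0$, and it tends to $-\infty$ as $r\to\infty$, uniformly in $q$.

Choose continuous functions $\chi_i:M\to[0,1]$ with support in $U_i$ and $\max_i\chi_i\equiv1$, and set
\[
\omega_{q,r}=\omega^1_{q,\chi_1(q)r}*\dots*\omega^l_{q,\chi_l(q)r},
\]
where factors with $\chi_i(q)=0$ are trivial. These loops have bounded speed and depend continuously on $(q,r)\in M\times[0,\infty)$, and $\omega_{q,0}$ is trivial. Their $\S_{\kappa_+}$-action is at most $C:=lC_0$. For $r=r_0$ large enough, it is at most $-R$ for all $q$.

For $\gamma=(x,T)$ define
\[
\Gamma(\gamma,re^{2\pi i\sigma})=(-\sigma)\cdot\bigl((\sigma\cdot\gamma)*\omega_{x(\sigma),\,rr_0}\bigr).
\]
Translations and dilations act strongly continuously on $L^2$, and the inserted loops have bounded speed. Hence $\Gamma$ is continuous, including at $r=0$. Equivariance and (i) are read off from the formula. Properties (ii) and (iii) follow from the additivity of the action and from $\S_\kappa\leq\S_{\kappa_+}$.
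\end{proof}

\section{The minimax values}\label{sec:minimax}

From now on, $a$ is a class with $\|a\|>0$ which is visible at an energy $\kappa_-\in(0,c_u)$. We fix $s_0,s_1,e,z,j$ as in the definition. Let $Z$ and $Z'\subset Z$ be the compact supports of a relative cycle representing $z$ and of its boundary. Choose $\kappa_+\in(\kappa_-,c_u)$ and $\delta\in(0,s_1-s_0)$ such that
\begin{equation}\label{start}
\S_{\kappa_+}<s_1-\delta\ \text{ on }Z,\qquad \S_{\kappa_+}<s_0-\delta\ \text{ on }Z'.
\end{equation}
Let $I=(\kappa_-,\kappa_+)$, and let $C\geq\delta$ be a constant as in Lemma \ref{push}. None of these data depends on the prime chosen next.

Let $p$ be an odd prime which does not divide $\langle e,z\rangle$, and let $G=\Z/p\subset\T$ act on $\M_{a^p}$. We write $H^*$ for Alexander--Spanier cohomology with coefficients in $\F_p$, and $H^*_G$ for the associated Borel cohomology. Let $u\in H^2_G(\mathrm{pt})$ be the Euler class of the representation $\D$. If $G$ acts trivially on a compact pair, its Borel cohomology is $H^*\otimes H^*_G(\mathrm{pt})$. In that case multiplication by $u$ is injective, and no non-zero class of $H^*\otimes 1$ is divisible by $u$.

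By a \emph{pair} we mean a pair $B\subset A$ of compact $G$-invariant subsets of $\M_{a^p}$. Its \emph{height} at energy $\kappa$ is
\[
h_\kappa(A,B)=\max\Bigl\{\max_A\S_\kappa-ps_1,\ \max_B\S_\kappa-ps_0\Bigr\}.
\]
This is a non-decreasing function of $\kappa$. We call the pair \emph{admissible} if $h_{\kappa_-}(A,B)<0$.

The fixed points of $G$ are the iterates $\beta^p$, and $\S_\kappa(\beta^p)=p\,\S_\kappa(\beta)$. Extend $e$ by zero to the components of $\M$ other than $\M_a$, and pull it back by $\beta^p\mapsto\beta$. For each admissible pair this gives a class in $H^j(A^G,B^G)\subset H^j_G(A^G,B^G)$, which we still call $e$. On open subsets of $\M$, singular and Alexander--Spanier cohomology agree, so this makes sense.

For $k\geq0$, we call an admissible pair \emph{$k$-essential} if $u^ke$ is not in the image of the restriction map
\[
H^*_G(A,B)\longrightarrow H^*_G(A^G,B^G).
\]
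By excision and the exact sequence of the triple $(A,A^G\cup B,B)$, this means that the coboundary
\begin{equation}\label{obstruction}
\partial(u^ke)\in H_G^{2k+j+1}(A,A^G\cup B)
\end{equation}
is not zero. We call the pair \emph{$(-1)$-essential} if $e\neq0$ in $H^j(A^G,B^G)$.

\begin{Lemma}\label{invariance}
Let $\kappa\in I$, and let $(A,B)$ be $k$-essential with $h_\kappa(A,B)<0$. Let $\psi_t$, $t\in[0,1]$, be an equivariant homotopy with $\psi_0=\mathrm{id}$ and $\S_\kappa\circ\psi_t\leq\S_\kappa$. Then $(\psi_1(A),\psi_1(B))$ is $k$-essential.
\end{Lemma}

\begin{proof}
All the pairs $(\psi_t(A),\psi_t(B))$ are admissible. By homotopy invariance, $\psi_1^*e=e$ on $(A^G,B^G)$. So an extension of $u^ke$ to the image pair would pull back to an extension to $(A,B)$. The case $k=-1$ is immediate.
\end{proof}

For $k\geq-1$ and $\kappa\in I$ we set
\[
c_k(\kappa)=c_{k,p}(\kappa)=\min\bigl\{0,\ \inf\{h_\kappa(A,B)\mid (A,B)\text{ is $k$-essential}\}\bigr\}.
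\]

\begin{Lemma}\label{steps}
The functions $c_k$ are non-decreasing on $I$, and
\begin{enumerate}
\item $-p(s_1-s_0)\leq c_k\leq0$;
\item $c_{-1}\leq-p\delta$;
\item $c_{k+1}\leq c_k+C$ for every $k\geq-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Monotonicity holds because the class of $k$-essential pairs does not depend on $\kappa$.

(i) If $h_\kappa(A,B)<-p(s_1-s_0)$, then $\S_{\kappa_-}<ps_0$ on $A$. So $e=0$ on $(A^G,B^G)$, and the pair is not essential.

(ii) The $p$-th iterates of the loops in $Z$ and $Z'$ form a pair of fixed points. Its height is less than $-p\delta$ by \eqref{start}. It is $(-1)$-essential because $\langle e,z\rangle\neq0$ modulo $p$.

(iii) We may assume that $c_k(\kappa)+C<0$. Let $(A,B)$ be $k$-essential with $h_\kappa(A,B)+C<0$. Take $\Gamma$ from Lemma \ref{push}, with $R=p(s_1-s_0)$, and set
\[
A'=\Gamma(A\times\D),\qquad B'=\Gamma\bigl((B\times\D)\cup(A\times\partial\D)\bigr).
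\]
Then $h_\kappa(A',B')\leq h_\kappa(A,B)+C$. It remains to show that $(A',B')$ is $(k+1)$-essential.

Suppose that $\xi\in H_G^*(A',B')$ restricts to $u^{k+1}e$. By the Thom isomorphism, $\Gamma^*\xi$ is the product of a class $\xi'\in H^*_G(A,B)$ with the Thom class of $(\D,\partial\D)$. Restrict to $(A^G,B^G)\times\{0\}$, where $\Gamma$ is the inclusion. This gives
\[
u\,\xi'=u^{k+1}e\qquad\text{in }H^*_G(A^G,B^G).
\]
If $k\geq0$, then $\xi'$ restricts to $u^ke$. If $k=-1$, then $e$ is divisible by $u$, and so it vanishes. In both cases $(A,B)$ is not $k$-essential, a contradiction.
\end{proof}

\section{The monotonicity argument}

The following lemma is a version of Struwe's argument, as used in \cite{con06} and \cite{amp15}, in which we keep track of the period. Its second part takes the place of the localization theorem.

\begin{Lemma}\label{mono}
There is a constant $D\geq1$, independent of $p$, with the following property. Let $k\geq0$ and $\tau\geq1$. Suppose that $c_k$ is differentiable at $\kappa\in I$, and that
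\[
c:=c_k(\kappa)<0,\qquad c_k'(\kappa)<\tau p .
\]
Then:
\begin{enumerate}
\item $\S_\kappa$ has a critical point in $\M_{a^p}$ with period at most $\tau p$ and with action $ps_1+c$ or $ps_0+c$;
\item $k\leq D\tau p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal K$ be the set of critical points described in (i). It is compact by (A) and (B), and it is $G$-invariant.

\smallskip

\emph{Step 1. For every open set $\mathcal N\supset\mathcal K$ there is a $k$-essential pair $(A,B)$ with $h_\kappa(A,B)<0$ and}
\begin{equation}\label{tight}
A\subset\{\S_\kappa<ps_1+c\}\cup\mathcal N,\qquad B\subset\{\S_\kappa<ps_0+c\}\cup\mathcal N.
\end{equation}

Let $\ep_i\downarrow0$. For large $i$ there are $k$-essential pairs with
\[
h_{\kappa+\ep_i}(A_i,B_i)<c+\tau p\,\ep_i<0 .
\]
Let $\psi$ be the flow of $V=-\nabla\S_\kappa/\sqrt{1+\|\nabla\S_\kappa\|^2}$ on $\M_{a^p}$. It is equivariant, and it is positively complete by (A). By Lemma \ref{invariance}, the pairs $(\psi_1(A_i),\psi_1(B_i))$ are $k$-essential. We claim that they satisfy \eqref{tight} for large $i$.

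Suppose that the first inclusion fails along a subsequence. Then there are $\gamma_i=(x_i,T_i)\in A_i$ with $\psi_1(\gamma_i)\notin\mathcal N$ and
\[
ps_1+c\leq\S_\kappa(\psi_1(\gamma_i))\leq\S_\kappa(\gamma_i)\leq\S_{\kappa+\ep_i}(\gamma_i)<ps_1+c+\tau p\,\ep_i .
\]
Since $\S_{\kappa+\ep_i}(\gamma_i)-\S_\kappa(\gamma_i)=\ep_iT_i$, we get $T_i<\tau p$. Since $d\S_\kappa[V]\leq-\|V\|^2$, we also get
\[
\int_0^1\|V(\psi_t(\gamma_i))\|^2\,dt\longrightarrow0 .
\]
So the lengths of these flow lines tend to zero, and we can pick one point on each of them to form a Palais--Smale sequence. By (A) and (B), a subsequence converges to a point of $\mathcal K$. The corresponding points $\psi_1(\gamma_i)$ converge to the same limit, which contradicts $\psi_1(\gamma_i)\notin\mathcal N$. The second inclusion is proved in the same way.

If $\mathcal K$ were empty, the choice $\mathcal N=\emptyset$ would give a $k$-essential pair of height less than $c$. This proves (i).

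\smallskip

\emph{Step 2. Reduction to finite dimension near $\mathcal K$.}

Fix $D_0$ with $1/D_0<\min\{\ep_0,\rho_0/\sqrt{2\kappa_+}\}$, and let $m=\lceil D_0\tau\rceil p$. Let $\mathcal O$ be the set of $(x,T)\in\M_{a^p}$ such that $T/m<\ep_0$ and
\[
\mathrm{dist}\bigl(x(i/m),x(s)\bigr)<\rho_0\qquad\text{for all $i$ and all }s\in[i/m,(i+1)/m].
\]
This set is open and contains $\mathcal K$. It is $G$-invariant because $p$ divides $m$.

On $\mathcal O$ we have the usual shortening homotopy $R_t$, $t\in[0,1]$ (see \cite[Chapter 4]{maz11}). It keeps $T$ fixed and replaces $x$, on each interval $[i/m,(i+t)/m]$, by the minimizer given by (C). It is equivariant and does not increase $\S_\kappa$. A loop in the image of $R_1$ is determined by $T$ and by its $m$ vertices.

Choose an invariant continuous function $\chi:\M_{a^p}\to[0,1]$ which has support in $\mathcal O$ and equals $1$ on an open neighborhood $\mathcal N$ of $\mathcal K$. Take the pair from Step 1 and deform it by the homotopy $\gamma\mapsto R_{t\chi(\gamma)}(\gamma)$. Call the resulting $k$-essential pair $(A,B)$ again. For $\eta>0$ put
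\[
A_1=A\cap\{\S_\kappa\leq ps_1+c-\eta\},\qquad B_1=B\cap\{\S_\kappa\leq ps_0+c-\eta\}.
\]
By \eqref{tight} and compactness, if $\eta$ is small then $A\setminus A_1$ and $B\setminus B_1$ lie in a compact invariant subset of $R_1(\mathcal O)$. Such a subset embeds equivariantly in $M^m\times\R$, a manifold of dimension $d=nm+1$.

\smallskip

\emph{Step 3. Proof of \textup{(ii)}.}

The group $G$ has prime order, so it acts freely outside its fixed set. Hence the groups
\[
H_G^*(A^G\cup B,\,A^G\cup B_1)\qquad\text{and}\qquad H_G^*(A,\,A^G\cup A_1)
\]
are the compactly supported cohomology groups of the quotients of $B\setminus(B_1\cup B^G)$ and of $A\setminus(A_1\cup A^G)$. These quotients are locally compact subsets of a $d$-dimensional manifold, so both groups vanish in degrees above $d$. By the exact sequences of the two relevant triples, and by excision, the restriction maps
\[
H^i_G(A,A^G\cup B)\longrightarrow H^i_G(A,A^G\cup B_1)\longrightarrow H^i_G(A_1,A_1^G\cup B_1)
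\]
are injective for $i>d+1$.

If $2k+j>d$, the class \eqref{obstruction} therefore stays non-zero on $(A_1,B_1)$. Then this pair is $k$-essential and has height at most $c-\eta$, which is impossible. Hence $2k\leq nm+1$, and (ii) holds with $D=n(D_0+1)$.
\end{proof}

\section{The proof of the Theorem}

We keep the data fixed in Section \ref{sec:minimax}. Let $I_0\subset I$ be the set of points at which all the countably many monotone functions $c_{k,p}$ are differentiable. It has full measure in $I$.

\begin{Lemma}\label{oneprime}
For each $\kappa\in I_0$ there are $b>0$ and $p_0$ with the following property. Let $p\geq p_0$ be a prime, let $\lambda\geq1$, and let $K\geq2D\lambda$ be an integer with $\lambda K\leq b\log p$. Suppose that
\begin{equation}\label{good}
\sum_{k=1}^{2Kp}c_{k,p}'(\kappa)\leq\lambda Kp^2 .
\end{equation}
Set $\tau=4C\lambda K/\delta$. Then $\S_\kappa$ has at least $\delta p/2C$ critical points in $\M_{a^p}$ which have pairwise different actions, have period at most $\tau p$, and are not $p$-fold iterates.
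\end{Lemma}

\begin{proof}
All values and derivatives are taken at $\kappa$. By \eqref{good}, some $k$ with $Kp<k\leq2Kp$ satisfies $c_k'<2\lambda p$. Since $k>2D\lambda p$, Lemma \ref{mono}(ii) forces $c_k=0$.

By Lemma \ref{steps}, the sequence $c_1,c_2,\dots$ starts at or below $-p\delta+2C$ and goes up by at most $C$ at each step. We have just seen that it reaches $0$ within $2Kp$ terms. So each of the intervals
\[
J_i=[-(i+1)C,-iC),\qquad 0\leq i\leq p\delta/C-3,
\]
contains a value $c_{k(i)}$ with $1\leq k(i)\leq2Kp$. There are at least $p\delta/C-3$ such intervals.

By \eqref{good}, at most $\lambda Kp/\tau=p\delta/4C$ of the indices $k(i)$ satisfy $c'_{k(i)}\geq\tau p$. For each of the others, Lemma \ref{mono}(i) gives a critical point $\gamma_i$ with period at most $\tau p$ and with action in $ps_1+J_i$ or in $ps_0+J_i$. These intervals are pairwise disjoint, because $\delta<s_1-s_0$.

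If $\gamma_i=\beta^p$, then $\beta$ is a critical point with period at most $\tau$ and with action in $s_1+J_i/p$ or in $s_0+J_i/p$. By Lemma \ref{sard} with $\ep=C/p$, this happens for at most $4e^{C_1\tau}\sqrt{p/C}$ indices $i$. Choose $b=\delta/(16CC_1)$. Then $e^{C_1\tau}\leq p^{1/4}$, and so at least
\[
\frac{3\delta}{4C}\,p-3-\frac{4}{\sqrt C}\,p^{3/4}
\]
critical points remain. For large $p$ this is at least $\delta p/2C$.
\end{proof}

\begin{Proposition}\label{interval}
The estimates \eqref{growth} hold for almost every $\kappa\in I$.
\end{Proposition}

\begin{proof}
We first check that the orbits given by Lemma \ref{oneprime} are geometrically distinct, also for different primes. Suppose that two of them, in the classes $a^p$ and $a^{p'}$, are iterates $\beta^i$ and $\beta^{i'}$ of one closed orbit $\beta$, up to time shifts. Comparing stable lengths and using $\|a\|>0$, we get $ip'=i'p$. If $p\neq p'$, then $p$ divides $i$, so $\beta^i$ is a $p$-fold iterate, which was excluded. If $p=p'$, then $i=i'$, so the two orbits have the same action and are the same member of the list.

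For a large integer $P$ let $\mathcal P$ be the set of primes in $[P,2P]$. By the prime number theorem, $\#\mathcal P\geq P/(2\log P)$. For an integer $K\geq1$ consider the non-negative function
\[
g_{K,P}=\frac1{\#\mathcal P}\sum_{p\in\mathcal P}\frac1{Kp^2}\sum_{k=1}^{2Kp}c'_{k,p}.
\]
The functions $c_{k,p}$ are monotone, so Lemma \ref{steps}(i) gives
\begin{equation}\label{mean}
\int_Ig_{K,P}\,d\kappa\leq2(s_1-s_0).
\end{equation}
If $g_{K,P}(\kappa)\leq\lambda/2$, then \eqref{good} holds for at least half of the primes in $\mathcal P$. Hence, for $\kappa\in I_0$ and $P\geq p_0$ large, the conditions
\begin{equation}\label{conditions}
\lambda\geq1,\qquad g_{K,P}(\kappa)\leq\lambda/2,\qquad K\geq2D\lambda,\qquad\lambda K\leq b\log P
\end{equation}
imply
\begin{equation}\label{count}
N_\kappa\Bigl(\frac{8C}{\delta}\,\lambda KP\Bigr)\geq\frac{\delta}{8C}\,\frac{P^2}{\log P}.
\end{equation}

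To prove the first estimate in \eqref{growth}, take
\[
P_i=\lceil e^{i^5}\rceil,\qquad \lambda_i=i^2,\qquad K_i=\lceil2Di^2\rceil .
\]
By \eqref{mean}, the set $\{g_{K_i,P_i}>\lambda_i/2\}$ has measure $O(i^{-2})$. Moreover $\lambda_iK_i=o(\log P_i)$. By the Borel--Cantelli lemma, for almost every $\kappa\in I$ the conditions \eqref{conditions} hold for all large $i$. Let $T_i=8C\lambda_iK_iP_i/\delta$. Then \eqref{count} gives $N_\kappa(T_i)\geq T_i^{2-o(1)}$. Since $N_\kappa$ is non-decreasing and $\log T_{i+1}/\log T_i\to1$, the first estimate follows.

For the second estimate, apply Fatou's lemma twice to \eqref{mean}. For almost every $\kappa\in I$ this gives
\[
\liminf_{K\to\infty}\ \liminf_{P\to\infty}\ g_{K,P}(\kappa)<\infty .
\]
So there are $\lambda\geq1$ and $K\geq2D\lambda$, depending on $\kappa$, such that $g_{K,P}(\kappa)\leq\lambda/2$ for infinitely many $P$. For all large such $P$ we have \eqref{count} with these fixed values of $\lambda$ and $K$. This is the second estimate.
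\end{proof}

\begin{proof}[Proof of the Theorem]
Let $\mathcal V\subset(0,c_u)$ be the set of energies at which some class of positive stable length is visible. By Proposition \ref{interval}, each point of $\mathcal V$ is the left end-point of an open interval on which \eqref{growth} holds almost everywhere. The union of these intervals is the union of countably many of them. The points of $\mathcal V$ outside this union have pairwise disjoint intervals, so there are only countably many such points. Hence \eqref{growth} holds for almost every $\kappa\in\mathcal V$.

Now let $\alpha$ be a closed magnetic geodesic as in the statement. If $\alpha$ is transversally non-degenerate, then so is the underlying prime orbit, whose class also has positive stable length. In this case, and when $\alpha$ is a strict local minimizer, Lemma \ref{visible} shows that $\kappa\in\mathcal V$. If $\alpha$ is a local minimizer which is not strict, then other critical circles accumulate on $\T\cdot\alpha$. In that case $N_\kappa(T)=+\infty$ for large $T$, and \eqref{growth} holds trivially.
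\end{proof}

\begin{proof}[Proof of the Corollary]
We use the following result of \cite{tai92} and \cite{cmp04}, in the form explained in \cite[Section 2]{amp15}. Fix $\kappa_1\in(c_u,c_0)$. There is a finite cover $\widehat M$ of $M$ on which the functional
\[
\mathcal T_\kappa(\Pi)=\sqrt{2\kappa}\,\ell(\partial\Pi)+\int_\Pi d\theta,
\]
defined on compact embedded subsurfaces $\Pi\subset\widehat M$, takes a negative value $-\eta$ for $\kappa=\kappa_1$. For each $\kappa\in(0,\kappa_1]$ it has a minimizer $\Pi_\kappa$. The boundary components of $\Pi_\kappa$, traversed at speed $\sqrt{2\kappa}$, project to local minimizers of $\S_\kappa$.

Since $\mathcal T_\kappa(\Pi_\kappa)\leq-\eta$, the length of $\partial\Pi_\kappa$ stays bounded as $\kappa\uparrow c_u$. By the definition of $c_u$, every contractible curve $\gamma$ satisfies $\sqrt{2c_u}\,\ell(\gamma)+\int_\gamma\theta\geq0$. If all components of $\partial\Pi_\kappa$ were contractible, Stokes' theorem would therefore give
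\[
-\eta\geq\mathcal T_\kappa(\Pi_\kappa)\geq-\bigl(\sqrt{2c_u}-\sqrt{2\kappa}\bigr)\,\ell(\partial\Pi_\kappa).
\]
This is impossible for $\kappa$ close to $c_u$. For such $\kappa$ we thus have a non-contractible local minimizer of $\S_\kappa$. Its class has positive stable length, because $M$ is an oriented surface, and the Theorem applies.
\end{proof}

\end{document}
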